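\documentclass[11pt]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Cx}{\mathbb C^\times}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\uk}{{\underline k}}
\newcommand{\ul}{{\underline l}}
\newcommand{\un}{{\underline n}}
\newcommand{\one}{\mathbf 1}
\newcommand{\spl}{\mathsf s}
\newcommand{\mrg}{\mathsf m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
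\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\setcounter{tocdepth}{1}

\title{Categorified quantum geometric Satake: $GL_n$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cautis and Kamnitzer showed that annular webs describe the equivariant K-theory of fibre products of convolution varieties over the affine Grassmannian. They asked how annular foams are related to the coherent sheaves themselves.

We answer this question for $GL_n$ over $\C$. Annular foams embed fully faithfully in the coherent convolution 2-category, as the heart of a bounded weight structure. For resolved slices in the affine Grassmannian we obtain two equivalences. Complexes of foams on the annulus are coherent sheaves on a Hamiltonian reduction of the slice. Complexes of foams on the disc are the singularity category of a hypersurface in the slice.

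As an application, we identify the $\gl_n$ Khovanov--Rozansky homology of the torus links $T(k,kd)$ with the cohomology of line bundles on the zero scheme of a vector field. Letting $d\to\infty$ proves the Gorsky--Oblomkov--Rasmussen conjecture on stable torus knot homology in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The K-theoretic geometric Satake equivalence}
Fix $n\ge2$. Let $G=GL_n$, $\g=\gl_n$ and $\cO=\C[[z]]$, and let $Gr$ be the affine Grassmannian of $G$. To a sequence $\uk=(k_1,\dots,k_r)$ with $1\le k_i\le n$ one attaches the smooth projective variety
$$Y(\uk)=\{\cO^n=L_0\subset L_1\subset\dots\subset L_r:\ \dim L_i/L_{i-1}=k_i,\ zL_i\sub\!\!\ L_{i-1}\}.$$
It maps to $Gr$ by taking $L_r$, and we put $Z(\uk,\ul)=Y(\uk)\times_{Gr}Y(\ul)$. Entries equal to $n$ do not change $Y(\uk)$. Write $V(\uk)$ for the tensor product of the $U_q\mathfrak{sl}_n$-modules $\bigwedge^{k_i}_q\C_q^n$. Our starting point is the following theorem of Cautis and Kamnitzer.

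\begin{Theorem}[\cite{CK}]\label{th:CK}
Over $\C(q)$, the group $K^{SL_n\times\Cx}(Z(\uk,\ul))$ is isomorphic to the space of annular $SL_n$ webs from $\uk$ to $\ul$, and to the space of equivariant module maps $\cO_q(SL_n)\otimes V(\uk)\to\cO_q(SL_n)\otimes V(\ul)$.
\end{Theorem}

Two questions are left open in the introduction of \cite{CK}. The first is categorification. Webs are categorified by foams and K-theory by coherent sheaves, so a 2-functor from annular foams to coherent sheaves on the $Z(\uk,\ul)$ was predicted there, but not its behaviour on morphisms. The second concerns $\Hom_{U_q\mathfrak{sl}_n}(V(\uk),V(\ul))$, the space of webs in a disc. At $q=1$ this is the top homology of $Z(\uk,\ul)$, and a K-theoretic replacement for top homology was missing. We answer both questions.

\subsection{A categorified version}
Let $AFoam_n$ be the 2-category of outward directed $\gl_n$ webs and foams on the annulus (section \ref{sec:foams}), with grading shift $\la1\ra$. Let $CohConv(Gr)$ be the 2-category whose 1-morphisms from $\uk$ to $\ul$ are the $G(\cO)\rtimes\Cx$-equivariant coherent complexes on the derived fibre product $Z(\uk,\ul)$ (section \ref{sec:cohconv}). We write $\{1\}$ for the twist by the basic character of $\Cx$, and on all geometric categories we put $\la1\ra=[1]\{-1\}$.

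\begin{Theorem}\label{th:A}
There is a 2-functor $\Phi:AFoam_n\to CohConv(Gr)$ which is the identity on objects and commutes with $\la1\ra$. Suppose that $\ul=(n,\ul',n)$. Then, for $A,B\in AFoam_n(\uk,\ul)$,
$$\Hom(A,B)\xrightarrow{\ \sim\ }\Hom(\Phi A,\Phi B),\qquad \Hom(\Phi A,\Phi B[i])=0\ \text{ for }i>0,$$
and the objects $\Phi A$ generate $CohConv(Gr)(\uk,\ul)$.
\end{Theorem}

Every morphism category of $CohConv(Gr)$ is of this form, since we may add two entries $n$ to both sequences. Thus each of them has a bounded weight structure whose heart consists of annular foams. In particular, $K^{G\times\Cx}(Z(\uk,\ul))$ is the split Grothendieck group of $AFoam_n(\uk,\ul)$, over $\Z[q^{\pm1}]$.

The groups $\Hom(\Phi A,\Phi B[i])$ need not vanish for $i<0$. To remove them we pass to slices. Suppose that $\sum k_i=nd$, and let $\un=(n,\dots,n)$ have $d$ entries. This object plays the role of the empty sequence. Let $\cW(\uk)\subset Y(\uk)$ be the preimage of the transversal slice through $z^{-d}L_0$. It is a symplectic variety with a moment map $\mu:\cW(\uk)\to\g$, and it contains the projective variety $Z=Z(\un,\uk)$. A subscript $Z$ will mean set-theoretic support on $Z$.

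\begin{Theorem}\label{th:B}
There is an equivalence of triangulated categories
$$K^b(AFoam_n(\un,\uk))\cong\Coh_Z^{G\times\Cx}(\mu^{-1}(0)),$$
where $\mu^{-1}(0)$ is the derived zero fibre.
\end{Theorem}

Now let $e\in\g$ be a principal nilpotent, and let $\cW_e(\uk)\subset\cW(\uk)$ be the hypersurface $\operatorname{tr}(e\mu)=0$. It is preserved by the two-dimensional torus $\bT$ generated by loop rotation and the principal cocharacter. Let $\Sing(\uk)$ be its singularity category with support on $Z$, that is, the idempotent completion of $\Coh^\bT_Z(\cW_e(\uk))$ modulo perfect complexes. Let $\overline{Foam}_n(\un,\uk)$ be the non-equivariant $\gl_n$ foam category of the disc.

\begin{Theorem}\label{th:C}
There is an equivalence of triangulated categories
$$K^b(\overline{Foam}_n(\un,\uk))\cong\Sing(\uk).$$
\end{Theorem}

Since foams categorify webs \cite{QR,CKM}, this gives
$$K_0(\Sing(\uk))\otimes\C(q)\cong\Hom_{U_q\mathfrak{sl}_n}(\C(q),V(\uk)).$$
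So the replacement for top homology is the K-theory of a singularity category.

\subsection{Torus links}
Let $KR_n$ denote $\gl_n$ Khovanov--Rozansky homology over $\C$ \cite{KR}. For $n=2$ this is Khovanov homology. Let $J_i=\sigma_{i-1}\cdots\sigma_1\sigma_1\cdots\sigma_{i-1}$ be the Jucys--Murphy braids on $k$ strands. The closure of $(J_1\cdots J_k)^d$ is the torus link $T(k,kd)$. Let $Y^e$ be the derived zero scheme of the vector field $e$ on $Y(1^k)$.

\begin{Theorem}\label{th:D}
For any integers $a_1,\dots,a_k$, the homology $KR_n$ of the closure of $J_1^{a_1}\cdots J_k^{a_k}$ is isomorphic to
$$H^*\Bigl(Y^e,\ \bigotimes_i(L_i/L_{i-1})^{-a_i}\Bigr).$$
\end{Theorem}

The two gradings are described in section \ref{sec:JM}. When all $a_i=0$ we recover the homology of the unlink, which is $H^*(Y(1^k))$, in the form given by Carrell and Lieberman \cite{CL}. In the opposite limit we obtain the following.

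\begin{Corollary}\label{cor:GOR}
As a bigraded vector space, the stable homology $KR_n(T(k,\infty))$ is the homology of
$$\C[u_0,\dots,u_{k-1}]\otimes\Lambda[\xi_0,\dots,\xi_{k-1}],\qquad \partial\xi_j=\sum_{i_1+\dots+i_n=j}u_{i_1}\cdots u_{i_n}.$$
\end{Corollary}

This was conjectured by Gorsky, Oblomkov and Rasmussen \cite{GOR} for $n=2$, and with Shende \cite{GORS} for all $n$. We do not address the version over $\Z$.

\subsection{Outline of the proofs}
All of our functors pass through a 2-category $\cH$ of coherent sheaves on parabolic Steinberg stacks for $GL_m$, where $m=\sum k_i$.
$$\xymatrix{AFoam\ar[r]\ar[d]&\cH\ar[d]&\\ AFoam_n\ar[r]&\cH^{\le n}\ar[r]&CohConv(Gr)}$$

\subsubsection{Steinberg stacks}
The top arrow is fully faithful. On the object $1^m$ this comes from Bezrukavnikov's equivalence \cite{Be}, and the other objects are recovered from separable algebras. Killing the labels greater than $n$ corresponds to keeping only the nilpotent operators with at most $n$ Jordan blocks. This gives $\cH^{\le n}$.

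\subsubsection{A weight estimate}
The last arrow enlarges morphism spaces by infinitely many terms, which come from a unipotent gerbe and from the normal directions in $Gr$. We show that all these terms have weight at least $2$ (Proposition \ref{pr:weights}). Hence they do not affect the heart.

\subsubsection{Slices}
On a slice, Serre duality turns the vanishing for $i>0$ into vanishing for $i<0$. In the singularity category, the line bundle which winds a strand around the annulus becomes trivial. This fills in the hole of the annulus, and turns the Jucys--Murphy braids into line bundles.

\subsection{Relationship to other work}

\subsubsection{Convolution categories}
The correspondences which we attach to vertices of webs go back to \cite{CKL,Ca}. The closest work to Theorem \ref{th:A} is by Dumanski and Krylov \cite{DK}. They construct functors from the truncated Steinberg categories to equivariant sheaves on convolution varieties. After adding entries equal to $n$, they show that these functors are isomorphisms on K-theory and match canonical bases. We use the same passage and the same padding. What we add is the determination of the morphisms. The parabolic form of Bezrukavnikov's equivalence is due to Chen and Dhillon \cite{CD}. We derive the graded 2-categorical statement that we need directly from \cite{Be}.

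\subsubsection{Slices}
For $n=2$, Anno and Nandakumar \cite{AN} identified annular crossingless matchings with simple exotic sheaves on the slice. Webster \cite{We} describes coherent sheaves on slices by cylindrical KLRW algebras, using tilting bundles where we use compactly supported objects. Our use of Serre duality is modelled on Kaledin's Koszulity argument in \cite{BM}. Theorem \ref{th:C} may be viewed as a coherent counterpart of the description of the arc algebra by Abouzaid and Smith \cite{AS}.

\subsubsection{Link homology}
Link homologies defined using $Y(\uk)$ are studied in \cite{CK2,Ca}. The scheme $Y^e$ is a flag Hilbert scheme of the plane curve $x^n=0$, so Theorem \ref{th:D} fits the proposals of Gorsky, Negu\c t and Rasmussen \cite{GNR} and of Oblomkov and Rozansky \cite{OR}. The closest result to Corollary \ref{cor:GOR} that we know is by Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW}. They identify this Koszul homology with the second page of a spectral sequence converging to the stable homology.

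\section{Foams and annular foams}\label{sec:foams}

\subsection{Foams in a rectangle}
For a composition $\uk$ of $m$, let $W_\uk\subset S_m$ be the Young subgroup. Let $w_\uk$ be its longest element and $\ell_\uk$ the length of $w_\uk$.

A web is a composite of merges $(k,l)\to(k+l)$ and splits $(k+l)\to(k,l)$. Attach to each edge labelled $k$ the ring of symmetric polynomials in $k$ variables, and identify the incoming and outgoing alphabets at each vertex. This turns a web into a singular Bott--Samelson bimodule. A foam is a decorated singular cobordism whose generic slices are webs, and it induces a map of these bimodules. In the 2-category $Foam$, two linear combinations of foams are identified if they induce the same map. Every bimodule map arises in this way \cite{KRW}.

In all foam categories we adjoin shifts, direct sums and summands, and $\Hom$ means morphisms of degree zero. We write $\Hom^j(A,B)=\Hom(A,B\la j\ra)$. Thus $Foam$ is the 2-category of singular Soergel bimodules of type $A$. The full split $\spl_\uk:\uk\to1^m$ has a left adjoint $\mrg_\uk$, which is a shift of the full merge. The counit $\mrg_\uk\spl_\uk\to\one$ is split surjective, and
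\begin{equation}\label{eq:sm}
\spl_\uk\mrg_\uk\cong B_{w_\uk}\la\ell_\uk\ra,
\end{equation}
where $B_w$ is the indecomposable Soergel bimodule.

\subsection{Annular foams}
An annular web is a web in the annulus whose edges cross the concentric circles transversely and outwards. An annular foam is a foam in the thickened annulus whose generic slices are annular webs. We take these up to isotopy and impose the relations of $Foam$ in every box, a box being the product of an annular sector with a time interval. This defines $AFoam$. Since the relations are local, annular webs and foams still define bimodules and bimodule maps.

We obtain $Foam_n$ and $AFoam_n$ by killing every foam with a facet labelled by a number greater than $n$. As in \cite{QR}, all webs are directed, and an edge labelled $n-k$ stands in for a reversed edge labelled $k$.

\subsection{The object $1^m$}
Let $\cD$ be the extended affine diagrammatic Hecke category of $GL_m$, over $\C[x_1,\dots,x_m]$ \cite{EW,MT,El}. It is generated by objects $B_i$, $i\in\Z/m$, and an invertible object $R$ with $RB_i\cong B_{i+1}R$. (When $m=1$ there are no $B_i$.) We call a product of these generators a word.

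\begin{Proposition}\label{pr:regular}
There is a monoidal equivalence $\cD\to AFoam(1^m,1^m)$. It takes $B_i$ to the web which merges and splits strands $i,i+1$, and takes $R$ to the rotation by one step.
\end{Proposition}
\begin{proof}
The relations of $\cD$ which involve $R$ are isotopies. Each of the other generators and relations belongs to a finite parabolic subgroup, so it can be drawn in a box. Hence the functor exists. Its composition with the passage to bimodules is the usual functor from $\cD$ to bimodules, which is faithful \cite{EW,Ab}.

Let $w:1^m\to1^m$ be an annular web. Cut it along circles into layers so thin that each layer misses some radial segment. On each circle insert $\mrg_\uk\spl_\uk$, which has the identity as a summand. Then $w$ is a summand of a product of webs $1^m\to1^m$, each of which is, up to rotations, a web in a rectangle. Such a web is a summand of a sum of shifted words. So we get a sum of shifted words $E_w$ and maps $\iota_w:w\to E_w$ and $p_w:E_w\to w$ with $p_w\iota_w=1$. This proves essential surjectivity.

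Call $f:w\to w'$ \emph{diagrammatic} if $\iota_{w'}fp_w$ comes from $\cD$. Any two choices of $(\iota_w,p_w)$ are connected by adding or removing circles, and by changing the segment or the splitting within one layer. For each such change the comparison map is, up to rotation isomorphisms, a foam in a rectangle between sums of words. All such foams come from $\cD$ \cite{EW}. So being diagrammatic does not depend on the choices. For the same reason a foam supported in a small box is diagrammatic, since we may put the box within one layer. These foams generate all morphisms, and diagrammatic morphisms are closed under composition. Thus the functor is full.
\end{proof}

\subsection{Reduction to $1^m$}
The following is a standard property of separable adjunctions (see \cite{DR}).

\begin{Lemma}\label{lem:reduce}
Let $\cP$ be a graded linear 2-category with idempotent complete morphism categories, whose objects are the compositions of $m$. Suppose that for each $\uk$ we have $\spl_\uk:\uk\to1^m$ with a left adjoint $\mrg_\uk$ whose counit is split surjective. Suppose also that we have a monoidal equivalence $\cD\cong\cP(1^m,1^m)$ under which \eqref{eq:sm} holds. Then it extends to an equivalence from the part of $AFoam$ on these objects to $\cP$, preserving the $\spl_\uk$.
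\end{Lemma}
\begin{proof}
The object $A_\uk=\spl_\uk\mrg_\uk$ is a separable algebra. The functor $F\mapsto\spl_\ul F\mrg_\uk$ goes from $\cP(\uk,\ul)$ to $(A_\ul,A_\uk)$-bimodules in $\cD$. It takes $\mrg_\ul B\spl_\uk$ to the free bimodule on $B$, and it is fully faithful on these objects by adjunction. Every 1-morphism is a summand of such an object, and every bimodule is a summand of a free one. So the functor is an equivalence. It takes composition to the relative tensor product, since $(\mrg\spl)^2\rightrightarrows\mrg\spl\to\one$ is a split coequalizer.

The same applies to $AFoam$, so it remains to compare the two algebra structures on $A=B_{w_\uk}\la\ell_\uk\ra$. We have $AA\cong\bigoplus_{x\in W_\uk}A\la2\ell(x)\ra$, while $\End^{<0}(A)=0$ and $\End(A)=\C$. Hence $\Hom(AA,A)$ is one-dimensional, and the two structures differ by rescaling $A$.
\end{proof}

\section{Convolution categories}

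\subsection{Notation}
Fibre products and functors are derived, and $\Coh$ is the bounded derived category of coherent sheaves. ``Generate'' means under shifts, cones and summands. We normalize loop rotation so that multiplication by $z$ is a map $L\to L\{2\}$.

Let $j:X\to X'$ be a closed embedding with cotangent complex $\bL_j$, and let $A\in\Coh(X)$. We use three standard facts (see \cite[Ch.~9]{GR}, and \cite{BN} for the second).
\begin{enumerate}
\item[(E1)] The complex $j^*j_*A$ has a filtration with subquotients $A\otimes\Sym^p\bL_j$ for $p\ge0$. The projection to the term $p=0$ is the counit.
\item[(E2)] If $j$ admits a retraction, then $j^*j_*\cO_X\cong\Sym\bL_j$. This is the Hochschild--Kostant--Rosenberg isomorphism for the retraction, pulled back along $j$.
\item[(E3)] If $X$ is the zero fibre of an equivariant map from $X'$ to a representation $N$, then $A$ has a filtration with subquotients $j^*j_*A\otimes\Sym^p(N^\vee)[2p]$ for $p\ge0$. This is the Koszul resolution for an exterior algebra.
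\end{enumerate}
In these filtrations, only finitely many terms contribute to a given cohomological degree.

We also need weight structures \cite{Bo}. Let $\cP$ be an idempotent complete additive subcategory which generates a triangulated category $\cC$. If $\Hom(A,B[i])=0$ for $A,B\in\cP$ and $i>0$, then $\cP$ is the heart of a bounded weight structure, and $K_0(\cC)$ is the split Grothendieck group of $\cP$. We call the objects of $\cP$ \emph{pure}. An object has \emph{weights $\ge a$} if it is built by extensions and summands from the $\cP[i]$ with $i\ge a$. If the vanishing holds for all $i\ne0$ and $\cC$ has a dg enhancement, as all our categories do, then $\cC\cong K^b(\cP)$.

In our examples $\la1\ra$ preserves $\cP$, so $[1]$ and $\{1\}$ both raise weights by one.

\subsection{Steinberg stacks}
Let $\cT=\gl_m/(GL_m\times\Cx)$. It carries a rank $m$ bundle $M$ with an operator $z:M\to M\{2\}$. Let $\cN(\uk)\to\cT$ be the stack of flags $F_\bullet$ in $M$ of type $\uk$ with $zF_i\subset F_{i-1}$. We define a 2-category by
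$$\cH(\uk,\ul)=\Coh(\cN(\uk)\times_\cT\cN(\ul)),$$
with composition given by convolution. We regard a vector bundle on $\cN(\uk)$ as a 1-morphism supported on the diagonal. In particular, if $k_i=1$ we have the line bundle $X_i=(F_i/F_{i-1})^\vee$.

Restricting to the open substack of $\cT$ where $\dim\ker z\le n$ gives $\cN^{\le n}(\uk)$ and a 2-category $\cH^{\le n}$.

\subsection{The category $CohConv(Gr)$}\label{sec:cohconv}
Let $Q_m$ be the Quot scheme of $\C[z]$-lattices $L$ which contain $L_0=\C[z]^n$ with colength $m$. It is smooth, and $Y(\uk)$ maps to its punctual locus. The maps $L\mapsto z^{-1}L$ embed $Q_m$ in $Q_{m+n}$, and the formal neighbourhoods of the punctual loci exhaust a component of $Gr$. So the derived fibre product $Z(\uk,\ul)$ is the union of the derived schemes
$$Z_s=Y(\uk)\times_{Q_{m+ns}}Y(\ul),\qquad s\ge0,$$
which all have the same classical truncation. We put
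$$CohConv(Gr)(\uk,\ul)=\varinjlim_s\Coh^{G(\cO)\rtimes\Cx}(Z_s),$$
the limit being taken along pushforward. Composition is convolution.

As usual, equivariance for $G(\cO)$ means the limit over its large finite-dimensional quotients. These act on $Z_s$ because the smooth group scheme $G(\C[z]/f^N)$ acts on the Quot scheme, where $f$ is the characteristic polynomial of $z$ on $L/L_0$.

The map $L\mapsto M=L/L_0$ from $Q_m$ to $\cT$ is smooth, and the pullback of $\cN(\uk)$ is $Y(\uk)$. The kernel of $z$ on $M$ lies in $z^{-1}L_0/L_0$. Therefore pullback to $Z_0$ followed by pushforward defines a 2-functor
\begin{equation}\label{eq:Psi}
\Psi:\cH^{\le n}\to CohConv(Gr).
\end{equation}

\section{From annular foams to Steinberg stacks}

\subsection{Splits and merges}
Let $\uk'$ refine $\uk$. Let $\pi:C\to\cN(\uk)$ be the bundle of refinements of the flag to type $\uk'$, and let $\ell$ be its relative dimension. We have a closed embedding $\iota:C\to\cN(\uk')$ with normal bundle $\Omega_\pi\{2\}$. Let $\spl\in\cH(\uk,\uk')$ be $\cO_C$, the kernel of $\iota_*\pi^*$. These kernels compose transitively.

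By Grothendieck duality, $\spl$ has left adjoint $\mrg=\omega_\pi[\ell]$ and right adjoint $\mrg\la-2\ell\ra$. If $\cL$ is a line bundle on $\cN(\uk')$, then (E1) shows that $\mrg\cL\spl$ has a filtration with subquotients
\begin{equation}\label{eq:bigon}
\pi_*(\Omega_\pi^{\ell-p}\otimes\cL)[\ell+p]\{-2p\},\qquad0\le p\le\ell.
\end{equation}
When $\uk'=1^m$ we write $\spl_\uk$ and $\mrg_\uk$.

\begin{Lemma}\label{lem:bigon}
In $\cH(\uk,\uk)$ the following hold.
\begin{enumerate}
\item $\Hom^*(\one,\one[i])=0$ for $i\ne0$, and $\End^*(\one)$ has the Hilbert series of $\C[x_1,\dots,x_m]^{W_\uk}$, where $\deg x_i=2$.
\item $\mrg_\uk\spl_\uk\cong\bigoplus_{x\in W_\uk}\one\la2\ell(x)\ra$, and the counit is split surjective.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $\cN(\uk)=\mathfrak n/(P\times\Cx)$, where $P$ is a parabolic subgroup with Lie algebra $\mathfrak p=\mathfrak l\oplus\mathfrak n$. Apply (E1) to the diagonal. This filters $\RHom(\one,\one)$ by the $P$-cohomology of the representations
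$$\Sym(\mathfrak n^\vee)\otimes\Lambda^a(\gl_m/\mathfrak p)\otimes\Sym^b(\gl_m/\mathfrak n)\{2b\}[-a-2b].$$
A suitable central cocharacter of the Levi subgroup acts with negative weights on $\mathfrak n^\vee\cong\gl_m/\mathfrak p$. So only the invariants in $\Sym^b(\mathfrak l)\la-2b\ra$ contribute, and (1) follows.

The complex $\pi_*\Omega^i_\pi$ is a trivial bundle in degree $i$. Its rank is the number of elements of length $i$ in $W_\uk$. Hence the subquotients \eqref{eq:bigon} are the summands listed in (2), and the filtration splits by (1).
\end{proof}

For $1\le i<m$ put $B_i=\spl_\uk\mrg_\uk\la-1\ra$, where $\uk=(1^{i-1},2,1^{m-i-1})$. Using the counit and unit, define
$$T_i=\Cone(B_i\to\one\la1\ra)[-1],\qquad T_i^{-1}=\Cone(\one\la-1\ra\to B_i).$$
Finally put $R=X_1T_1\cdots T_{m-1}$ and $B_0=R^{-1}B_1R$.

\subsection{Bezrukavnikov's equivalence}
Let $D_I(Fl)$ be the Iwahori-equivariant constructible derived category of the affine flag variety of $GL_m$. We identify the coefficient field $\overline{\mathbb Q}_\ell$ with $\C$. We use the following results from \cite[Theorem 1 and \S11]{Be}. The equivalence has been conjugated by a line bundle to match our $B_i$.

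\begin{Theorem}[Bezrukavnikov]\label{th:Bez}
There is a monoidal equivalence from $D_I(Fl)$ to the version of $\cH(1^m,1^m)$ without $\Cx$-equivariance, with these properties.
\begin{enumerate}
\item It takes $IC_{s_i}$ to $B_i$ for $1\le i<m$.
\item It takes Wakimoto sheaves to line bundles on the diagonal. Explicitly, $X_{i+1}\cong T_iX_iT_i$, and $R$ corresponds to a generator of the group of elements of length zero.
\item The thick monoidal ideal generated by any $IC_w$ corresponds to the complexes supported over the closure of some nilpotent orbit.
\end{enumerate}
\end{Theorem}

Moreover, the graded $\Ext$ spaces between words in $D_I(Fl)$ are the morphism spaces of $\cD$ \cite[Part 3]{RW}. We now restore the action of $\Cx$.

\begin{Proposition}\label{pr:pure}
There is a fully faithful monoidal functor $\cD\to\cH(1^m,1^m)$ which preserves $B_i$, $R$ and $\la1\ra$. Its image generates, and $\Hom(A,B[i])=0$ for $A,B$ in the image and $i\ne0$.
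\end{Proposition}
\begin{proof}
For words $A,B$, the space $\Hom^j_\cD(A,B)$ is the non-equivariant group $\Hom(A,B[j])$. This decomposes as $\bigoplus_c\Hom_\cH(A,B\la j\ra\{c\})$. Call $c$ the defect. It is additive under both compositions. We must show that only defect zero occurs, and it is enough to check this on the generating morphisms of $\cD$.

Polynomials have defect zero by Lemma \ref{lem:bigon}(1). Every other generator spans its space $\Hom^j_\cD$, so it has a well-defined defect. The dots $\one\to B_i\la1\ra$ and $B_i\to\one\la1\ra$ are multiples of the unit and counit, so their defect is zero. If we cap off all the $B_i$ strands of any remaining generator with dots, we get a nonzero polynomial. So this generator has defect zero as well.

By Theorem \ref{th:Bez}, the words generate after we forget $\Cx$. Hence an ind-object which is right orthogonal to all their twists and shifts is zero. Thus these generate $\cH(1^m,1^m)$.
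\end{proof}

In particular $K_0(\cH(1^m,1^m))$ is the extended affine Hecke algebra. By Theorem \ref{th:Bez}(2) we have $X_{i+1}\cong T_iX_iT_i\{c_i\}$ for some $c_i$. The class $[M^\vee]=\sum[X_j]$ is central, because $M$ is pulled back from $\cT$. Now $[T_i]$ commutes with $[X_j]$ for $j\ne i,i+1$ and with $[X_i]+[T_iX_iT_i]$, but not with $[X_i]$. So $c_i=0$, and
\begin{equation}\label{eq:X}
\begin{gathered}
X_{i+1}\cong T_iX_iT_i,\\
X_1\cong RT_{m-1}^{-1}\cdots T_1^{-1},\qquad X_m^{-1}\cong R^{-1}T_1^{-1}\cdots T_{m-1}^{-1}.
\end{gathered}
\end{equation}

\subsection{Thick edges}

\begin{Lemma}\label{lem:thick}
The isomorphism \eqref{eq:sm} holds in $\cH$.
\end{Lemma}
\begin{proof}
We drop the subscript $\uk$ and put $A=\spl\mrg$ and $B=B_w\la\ell\ra$. By Lemma \ref{lem:bigon} and adjunction, $\End^*(\spl)$ has the Hilbert series of $\C[x_1,\dots,x_m]$, and $\End(A)=\C$. So $\spl$ and $A$ are indecomposable. Both $A$ and $B$ come with a unit $\eta$ from $\one$ and a counit $\epsilon$ to $\one\la2\ell\ra$.

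If $s_i\in W_\uk$, then $B_i\spl\cong\spl\la1\ra\oplus\spl\la-1\ra$ by transitivity and Lemma \ref{lem:bigon}. Computing in the split Grothendieck group and using Krull--Schmidt, we see that $B\spl$ is a sum of $|W_\uk|$ shifts of $\spl$. Thus $\spl$ is a summand of a free module over the Frobenius algebra $B$. It follows that $\eta_B\spl$ is split injective and $\epsilon_B\spl$ is split surjective. By adjunction, the splittings give maps $\phi:B\to A$ and $\psi:A\to B$ with $\phi\eta_B=\eta_A$ and $\epsilon_B\psi=\epsilon_A$.

We claim that $\epsilon_A\eta_A\ne0$. Up to shift, $\Hom^*(\one,A)$ and $\Hom^*(A,\one)$ are both $\End^*(\spl)$, with $\eta_A$ and $\epsilon_A$ corresponding to the identity. So over $\C(x_1,\dots,x_m)$ these spaces are one-dimensional and spanned by $\eta_A$ and $\epsilon_A$. In $D_I(Fl)$ they are the equivariant costalk of $A$ at the base point and the dual of its stalk. The base point is an isolated torus fixed point, so the localization theorem shows that the pairing between them is generically perfect. This proves the claim.

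Hence $\psi\phi\in\End(B)=\C$ is nonzero. So $B$ is a summand of the indecomposable object $A$.
\end{proof}

Let $\cP(\uk,\ul)\subset\cH(\uk,\ul)$ consist of the summands of the objects $\mrg_\ul B\spl_\uk$ with $B\in\cD$. By Lemma \ref{lem:thick}, these are closed under composition.

\begin{Theorem}\label{th:H}
There is an equivalence $AFoam\cong\cP$ which takes splits to the kernels $\spl$. Each $\cP(\uk,\ul)$ is the heart of a bounded weight structure on $\cH(\uk,\ul)$.
\end{Theorem}
\begin{proof}
The equivalence comes from Lemma \ref{lem:reduce}. A split $F:\uk\to\uk'$ is determined by the relation $\spl_{\uk'}F\cong\spl_\uk$, as we see by applying $\mrg_{\uk'}$ and using Krull--Schmidt. So it goes to $\spl$. Every $F\in\cH(\uk,\ul)$ is a summand of $\mrg_\ul(\spl_\ul F\mrg_\uk)\spl_\uk$. Hence generation and the vanishing of $\Hom(A,B[i])$ follow from Proposition \ref{pr:pure} and adjunction.
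\end{proof}

Lower bounds on weights add under convolution. Note that $T_i^{-1}$ has weights $\ge0$.

\section{From annular foams to $CohConv$}

\subsection{Truncation}

\begin{Proposition}\label{pr:trunc}
Restriction identifies $AFoam_n(\uk,\ul)$ with the heart of a bounded weight structure on $\cH^{\le n}(\uk,\ul)$.
\end{Proposition}
\begin{proof}
We may assume $m>n$. The category $\cH^{\le n}$ is the Verdier quotient of $\cH$ by the ideal $\cH^{>n}$ of complexes supported where $\dim\ker z>n$. Let $\mathcal I\subset\cP$ be the additive subcategory generated by the summands of webs with an edge labelled by a number greater than $n$. It lies in $\cH^{>n}$.

The locus $\dim\ker z>n$ in the nilpotent cone is the image of $\cN(n+1,1,\dots,1)$. By Lemma \ref{lem:thick}, it is the image of the support of $B_w$, where $w$ is the longest element of $S_{n+1}$. By Theorem \ref{th:Bez}(3), $\mathcal I$ therefore generates $\cH^{>n}(1^m,1^m)$ after we forget $\Cx$. As in the proofs of Proposition \ref{pr:pure} and Theorem \ref{th:H}, it then generates every $\cH^{>n}(\uk,\ul)$.

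So we are taking the quotient by a subcategory generated by pure objects. By \cite[Proposition 8.1.1]{Bo}, the weight structure descends, and the morphisms between pure objects in the quotient are those of $\cP$ modulo the ones which factor through $\mathcal I$. This quotient of $\cP$ is $AFoam_n$. It is idempotent complete because $\cP$ is Krull--Schmidt.
\end{proof}

\subsection{The weight estimate}
Suppose that the first and last entries of $\uk=(k_1,\dots,k_r)$ equal $n$. On $\cN^{\le n}(\uk)$ the kernel and cokernel of $z$ are then the rank $n$ bundles
$$V_-=F_1,\qquad V_+=M/F_{r-1}.$$

\begin{Proposition}\label{pr:weights}
If $d$ of the entries of $\uk$ equal $n$, then $V_+$ and $V_-^\vee$ have weights $\ge d-1$ in $\cH^{\le n}(\uk,\uk)$.
\end{Proposition}
\begin{proof}
Refine the last entry to $(n-1,1)$, and let $\cL$ be the quotient line bundle. On $\mathbb P^{n-1}$ the sheaves $\Omega^i(1)$ have no cohomology for $i>0$. So \eqref{eq:bigon} gives $\mrg\cL\spl\cong V_+\la2n-2\ra$. By Lemma \ref{lem:bigon}(2), this is a summand of $\mrg_\uk X_m^{-1}\spl_\uk$.

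For $i<r$, let $B_{(i)}$ be the object $B_w$ for the longest element of the $i$th factor of $W_\uk$. Put $B_{(r)}=\one$. Up to a shift $\la j\ra$, the kernel $\spl_\uk$ is a summand of $B_{(1)}\cdots B_{(r)}\spl_\uk$. So it is enough to bound the weights of $X_m^{-1}B_{(1)}\cdots B_{(r)}$.

In the formula \eqref{eq:X} for $X_m^{-1}$, group the factors $T_j^{-1}$ into consecutive products $C_1,\dots,C_r$ of lengths $k_1,\dots,k_{r-1},k_r-1$. Since $B_{(i)}$ commutes with $C_j$ for $j>i$, we get
$$X_m^{-1}B_{(1)}\cdots B_{(r)}\cong R^{-1}(C_1B_{(1)})\cdots(C_rB_{(r)}).$$
Every factor has weights $\ge0$. We claim that $C_iB_{(i)}$ has weights $\ge1$ if $i<r$ and $k_i=n$.

In $D_I(Fl)$, this object lives on a flag variety of $GL_{n+1}$. It is the $*$-extension of the constant perverse sheaf from the complement of a smooth Schubert divisor, the preimage of a hyperplane in $\mathbb P^n$. Let $w$ be the longest element of this copy of $S_{n+1}$, and let $x$ index the divisor. By Proposition \ref{pr:pure},
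$$C_iB_{(i)}\cong\Cone(B_x\la-1\ra\to B_w)\{c\}$$
for some $c$. The coefficient of $[B_w]$ in the class of the left side is $1$, so $c=0$. In $\cH^{\le n}$ we have $B_w=0$, and what remains has weight $1$. This proves the claim, and the bound for $V_+$.

The proof for $V_-^\vee$ is the same, with the order of the strands reversed and $X_1$ in place of $X_m^{-1}$.
\end{proof}

We will apply this through the following observation.

\begin{Lemma}\label{lem:compare}
Let $F$ be an exact functor on a category with a weight structure, and let $A,B$ be pure. Suppose that the cone of $\RHom(A,B)\to\RHom(FA,FB)$ is filtered by complexes $\RHom(A,B')$ where $B'$ has weights $\ge a$. If $a\ge1$, then $\Hom(FA,FB[i])=0$ for $i>0$. If $a\ge2$, then also $\Hom(A,B)\cong\Hom(FA,FB)$.
\end{Lemma}
\begin{proof}
The cone has cohomology only in degrees $\le-a$.
\end{proof}

\subsection{Proof of Theorem \ref{th:A}}
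Define $\Phi$ by composing Proposition \ref{pr:trunc} with \eqref{eq:Psi}. Let $\ul=(n,\ul',n)$. On $\cN^{\le n}(\ul)$ put
$$\cU_j=V_+\otimes V_-^\vee\{2j+2\},\qquad j\ge0.$$
By Proposition \ref{pr:weights}, $\cU_j$ has weights $\ge2j+4$. On $Y(\ul)$, with last lattice $L$, we have $V_-=z^{-1}L_0/L_0$ and $V_+=L/zL$. Therefore
\begin{equation}\label{eq:U}
\cU_j=\Hom(z^jL_0/z^{j+1}L_0,\ L/zL).
\end{equation}
We examine the two steps in the definition of $\Psi$.

The first step is pullback along a base change $a$ of the map
$$Y(\ul)/(G(\cO)\rtimes\Cx)\to\cN^{\le n}(\ul).$$
A point of the fibre over $M$ is a surjection $L\to M$ from a free $\cO$-module of rank $n$. As $M/zM$ has rank $n$, such surjections exist locally and are locally isomorphic. So this map is a gerbe, with automorphism group $1+\Hom_\cO(L,L_0)$.

Since $L_0\subset zL$, this group is pro-unipotent. It is filtered by the normal subgroups $1+\Hom_\cO(L,z^jL_0)$, and the subquotients are the vector groups $\cU_j^\vee$. Thus $a$ is a tower of gerbes banded by these vector bundles. It follows that $a_*\cO$ is a direct limit of complexes filtered by the graded pieces of the exterior algebra on $\bigoplus_j\cU_j$, with generators in cohomological degree $1$. Moreover
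$$\RHom(a^*A,a^*B)=\RHom(A,B\otimes a_*\cO).$$

The second step is pushforward along $j:Z_0\to Z_s$. Let $N$ be the normal bundle of $Q_m$ in $Q_{m+ns}$. The map $j$ is a base change of the diagonal $Q_m\to Q_m\times_{Q_{m+ns}}Q_m$, so $\bL_j=N^\vee[2]$. By (E1), $\RHom(j_*a^*A,j_*a^*B)$ is filtered by the complexes
$$\RHom(a^*A,\ a^*B\otimes\Sym^p(N)[-2p]).$$
The tangent spaces of the two Quot schemes are $\Ext^1(L/L_0,L)$ and $\Ext^1(L/z^sL_0,L)$. Hence
$$N=\Ext^1(L_0/z^sL_0,L)=\Hom_\cO(z^sL_0,L)/\Hom_\cO(L_0,L).$$
By \eqref{eq:U}, this is filtered by $\cU_1,\dots,\cU_s$.

Combining the two steps, the cone of $\RHom(A,B)\to\RHom(j_*a^*A,j_*a^*B)$ is filtered by complexes $\RHom(A,B\otimes\mathcal V)$. Here $\mathcal V$ is a summand of a nonempty tensor product of objects $\cU_j[-1]$ and $\cU_j[-2]$. All of these have weights $\ge2$. Lemma \ref{lem:compare} applies, and passing to the limit over $s$ gives both statements about morphisms.

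Finally, any object of $CohConv(Gr)(\uk,\ul)$ is built from equivariant sheaves on the classical truncation of $Z_0$. Such a sheaf has a finite filtration such that the unipotent automorphism groups of the gerbe act trivially on the subquotients. These subquotients are pulled back from $\cH^{\le n}(\uk,\ul)$, which is generated by webs. \qed

\section{Slices}

\subsection{The varieties}
Let $m=nd$. Let $S\subset\gl_m$ be the space of block companion matrices of the matrix polynomials $z^d+A_1z^{d-1}+\dots+A_d$. Thus $S=\bigoplus_{j=1}^d\g\{2j\}$ as a representation of $G\times\Cx$, and $0\in S$ is a nilpotent of Jordan type $(d^n)$.

We recall some facts from \cite{MV}. The space $S$ is a transversal slice in $\gl_m$, and it is also an open cell in $Q_m$ centred at $z^{-d}L_0$. Thus
$$\cW(\uk)=\cN(\uk)\times_\cT S$$
is open in $Y(\uk)$. It is also a Slodowy variety in the cotangent bundle of a partial flag variety. So it has a $G$-invariant symplectic form $T_\cW\cong\Omega_\cW\{2\}$, and $\mu=-A_1$ is a moment map. The fibre over $0\in S$ is $Z$, and $\cW(\un)$ is a point.

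The stack $\cN^{\le n}(\un)$ is the classifying stack of $G_d\rtimes\Cx$, where $G_d=G(\C[z]/z^d)$. Hence
$$\cH^{\le n}(\un,\uk)=\Coh^{G_d\rtimes\Cx}(\cW(\uk)\times_S0).$$
Let $S'\subset S$ be a linear subspace preserved by a reductive subgroup $H\subset G\times\Cx$. Then $\cH^{\le n}$ acts by convolution on the categories $\Coh^H_Z(\cW(\uk)\times_SS')$. Acting on the structure sheaf $\cO_0$ of the reduced point $\cW(\un)$ gives a functor
\begin{equation}\label{eq:act}
\cH^{\le n}(\un,\uk)\to\Coh^H_Z(\cW(\uk)\times_SS').
\end{equation}
It restricts the equivariance to $H$ and then pushes forward.

\begin{Lemma}\label{lem:generate}
The target of \eqref{eq:act} is generated by the images of annular webs tensored with representations of $H$.
\end{Lemma}
\begin{proof}
By d\'evissage and Proposition \ref{pr:trunc}, it suffices to show that $\Coh^H(Z)$ is generated by $G_d\rtimes\Cx$-equivariant sheaves tensored with representations of $H$. Here $Z$ has its reduced structure.

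We prove this for every reduced invariant closed subscheme $Z'\subset Z$, by noetherian induction. Choose an equivariant ample line bundle. On the smooth locus of $Z'$, its powers tensored with representations generate the $H$-equivariant perfect complexes, hence all coherent ones. The complexes supported on the singular locus are covered by induction.
\end{proof}

\subsection{Proof of Theorem \ref{th:B}}
Take $H=G\times\Cx$. On $\cN^{\le n}(\un)$, the operator $z^{d-1}$ is an isomorphism $V_+\to V_-\{2d-2\}$. So the adjoint representation is
$$\g=V_+\otimes V_-^\vee\{2-2d\}.$$
By Proposition \ref{pr:weights}, $\g$ has weights $\ge0$.

Restricting from $G_d$ to $G$ replaces $\RHom(A,B)$ by $\RHom(A,B\otimes\cO(G_d/G))$. The quotient $\cO(G_d/G)/\C$ is filtered by the positive symmetric powers of $\bigoplus_{j=1}^{d-1}\g\{2j\}$. These have weights $\ge2$.

By (E1), pushing forward to $\mu^{-1}(0)$ contributes the terms $\Lambda^p(\bigoplus_{j\ge2}\g\{2j\})[-p]$ for $p\ge1$. These have weights $\ge3$. By Lemma \ref{lem:compare}, the functor
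\begin{equation}\label{eq:B}
AFoam_n(\un,\uk)\to\Coh_Z^{G\times\Cx}(\mu^{-1}(0))
\end{equation}
is fully faithful. Its image generates by Lemma \ref{lem:generate}, since representations of $G\times\Cx$ extend to $G_d\rtimes\Cx$.

Now push forward to $\cW=\cW(\uk)$. The new terms $\Lambda^p(\g\{2\})[-p]$ have weights $\ge1$. Let $A,B$ be annular webs and let $V=\Sym^p\g$ for some $p$. Since $V$ has weights $\ge0$, the same filtrations give
\begin{equation}\label{eq:W}
\Hom^*_\cW(A,B\otimes V[i])=0
\end{equation}
for $i>0$. The symplectic form shows that $\omega_\cW[\dim\cW]\cong\cO\la\dim\cW\ra$. As our objects have proper support and $V$ is self-dual, Serre duality gives
$$\Hom^j_\cW(A,B\otimes V[i])^\vee\cong\Hom_\cW^{\dim\cW-j}(B,A\otimes V[-i]).$$
So \eqref{eq:W} holds for all $i\ne0$.

By (E3), the complex $\RHom_{\mu^{-1}(0)}(A,B)$ is filtered by the complexes $\RHom_\cW(A,B\otimes\Sym^p\g\la-2p\ra)$. So it has cohomology only in degree zero. Thus \eqref{eq:B} extends to an equivalence on the homotopy category. \qed

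\section{The disc}

\subsection{Non-equivariant foams}
The object $\un$ is a highest weight for skew Howe duality, so every object of $Foam_n(\un,\un)$ is a sum of shifts of $\one$ \cite{QR}. The ring $\End^*(\one)$ is non-negatively graded, with $\C$ in degree zero. It acts on the morphism spaces of $Foam_n(\un,\uk)$. We define $\overline{Foam}_n(\un,\uk)$ by setting its elements of positive degree to zero.

\subsection{The singularity category}
Choose a basis $v_1,\dots,v_n$ of $\C^n$ with $ev_1=0$ and $ev_{a+1}=v_a$. Let $\bT$ be the product of loop rotation and the subgroup $\operatorname{diag}(1,t,\dots,t^{n-1})$. Let $\varrho$ be the character of the second factor for which the vector field $e$ is an invariant section of the tangent bundle tensored with $\varrho$. Then $\mu_e=\operatorname{tr}(e\mu)$ is an invariant section of $\chi=\varrho\{2\}$. We write $\cW_e(\uk)$ for its derived zero locus.

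Let $j:\cW_e(\uk)\to\cW(\uk)$ be the inclusion. By (E1), for each coherent $A$ we have a natural triangle
$$j^*j_*A\to A\to A\otimes\chi^{-1}[2],$$
whose first term is perfect. So $\chi\cong[2]$ and $\varrho\cong\la2\ra$ in $\Sing(\uk)$. We also get the usual formula
\begin{equation}\label{eq:sing}
\Hom_{\Sing}(A,B)=\Hom_{\cW_e}(A,B\otimes\chi^{-p}[2p])\qquad\text{for }p\gg0.
\end{equation}
Splits, merges and line bundles preserve perfect complexes, and they generate $\cH^{\le n}$. So $\cH^{\le n}$ acts on the categories $\Sing(\uk)$.

\begin{Lemma}\label{lem:hole}
If $k_1=1$, then tensoring with $X_1\otimes\C z^{-1}v_1$ is isomorphic to the identity functor of $\Sing(\uk)$.
\end{Lemma}
\begin{proof}
Taking the coefficient of $z^{-1}v_1$ on the line $L_1/L_0\subset z^{-1}L_0/L_0$ gives an invariant section of this line bundle. Since $\mu$ is a moment map, the critical points of $\mu_e$ are the zeros of the vector field $e$. At such a point $L_1/L_0$ is stable under $e$, so it equals $\C z^{-1}v_1$. Thus the section vanishes only at smooth points of $\cW_e(\uk)$. The cone of multiplication by it on any coherent complex is therefore perfect.
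\end{proof}

\subsection{Proof of Theorem \ref{th:C}}
Acting on $\cO_0$ defines a functor $Foam_n(\un,\uk)\to\Sing(\uk)$.

First let $\uk=\un$. Then $\cW_e(\un)$ is the spectrum of an exterior algebra on one generator. The self-extensions of $\cO_0$ form a polynomial ring on the class $\cO_0\to\cO_0\otimes\chi^{-1}[2]$. By \eqref{eq:sing},
\begin{equation}\label{eq:point}
\Hom_{\Sing}(\cO_0,\cO_0\la j\ra[i])=\begin{cases}\C&\text{if }i=j=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular, for every $\uk$ our functor factors through $\overline{Foam}_n(\un,\uk)$.

Let $A,B:\un\to\uk$ be webs, and let $A'$ be the right adjoint of $A$. On both sides, morphisms from $A$ to $B$ are morphisms from $\one$ to $A'B$, which is a sum of shifts of $\one$. So \eqref{eq:point} shows that the functor is fully faithful on $\overline{Foam}_n(\un,\uk)$, and that $\Hom_{\Sing}(A\cO_0,B\cO_0[i])=0$ for $i\ne0$.

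It remains to prove generation. Let $\mathcal S(\uk)\subset\Sing(\uk)$ be generated by the webs in the disc. These subcategories are preserved by splits and merges, and hence by the $T_i^{\pm1}$. They are preserved by all characters of $\bT$, since $\{1\}=[1]\la-1\ra$ and $\varrho\cong\la2\ra$. By Lemma \ref{lem:hole}, $\mathcal S(1^m)$ is preserved by $X_1^{\pm1}$, and so by $R^{\pm1}$. Hence $\mathcal S(\uk)$ contains the image of every annular web. By Lemma \ref{lem:generate}, it is all of $\Sing(\uk)$. \qed

\section{Torus links}

\subsection{Braid closures}
Let $\uk=(1^k,(n-1)^k)$, so that $\un$ has $k$ entries. The web $\cup:\un\to\uk$ of $k$ nested cups is built as follows. From $(1^j,(n-1)^j,n^{k-j})$, move the first entry $n$ to the left past the entries $n-1$, using the web
\begin{equation}\label{eq:swap}
(n-1,n)\to(n-1,1,n-1)\to(n,n-1),
\end{equation}
and then split it as $(1,n-1)$.

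To a braid $\beta$ on the first $k$ strands we attach a complex of webs by the rule $\sigma_i\mapsto[B_i\to\one\la1\ra]$, with $B_i$ in degree zero. By \cite{QR}, up to an overall shift and the choice of mirror convention,
\begin{equation}\label{eq:KR}
KR_n^{i,j}(\widehat\beta)=\Hom_{K^b(\overline{Foam}_n)}(\cup,\beta\cup\la j\ra[i]).
\end{equation}
Let $T_\beta$ be the corresponding product of the kernels $T_i^{\pm1}$, defined on $\uk$ by the same cones as before. The equivalence of Theorem \ref{th:C} takes $\beta\cup$ to $T_\beta\cup\cO_0$. Indeed, a convolution of cones is filtered with the terms of the cube of resolutions as subquotients, and with the cube differentials as connecting maps.

Let $Y=Y(1^k)$ and $\cW=\cW(\uk)$. Embed $Y$ in $Z\subset\cW$ by
$$(L_1,\dots,L_k)\mapsto(L_1,\dots,L_k,z^{-1}L_{k-1},\dots,z^{-k}L_0).$$
This embedding has a retraction, given by forgetting the last $k$ lattices. Also $Y$ is Lagrangian, because it has half the dimension of $\cW$ and carries no nonzero 2-form. So its normal bundle is $N=\Omega_Y\{2\}$.

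\begin{Lemma}\label{lem:cup}
The object $\cup\cO_0$ is a shift of a line bundle on $Y$.
\end{Lemma}
\begin{proof}
Consider \eqref{eq:swap}, starting from lattices $L\subset L'\subset z^{-1}L'$. The split chooses a line $L''/L'$ in $z^{-1}L'/L'$. The merge requires $z:L''/L'\to L'/L$ to vanish. This cuts out the single point $L''=z^{-1}L$ transversely. So \eqref{eq:swap} acts by the evident isomorphism of varieties, up to a line bundle and a shift. The remaining splits are pullbacks to projective bundles followed by closed embeddings, and together they sweep out $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{th:D}}\label{sec:JM}
Let $\beta=\prod J_i^{a_i}$, and give the line bundle in the theorem the equivariant structure
$$\cL_a=\bigotimes_i(X_i\otimes\C z^{-1}v_1)^{a_i}.$$
We will show that a $\bT$-invariant class in $H^c(Y^e,\cL_a\otimes\varrho^b\{t\})$ corresponds to an element of \eqref{eq:KR} of bidegree
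\begin{equation}\label{eq:degrees}
(i,j)=(c+t,\ 2b-t).
\end{equation}

The relation $X_{i+1}\cong T_iX_iT_i$ holds on $\uk$ for $i<k$. Indeed, it holds after composing with $\spl_\uk$ by \eqref{eq:X}, and we may cancel $\spl_\uk$ by Lemma \ref{lem:bigon}(2) and Krull--Schmidt. Together with Lemma \ref{lem:hole}, this shows that $T_\beta$ acts on $\Sing(\uk)$ as tensoring with $\cL_a$. The line bundle in Lemma \ref{lem:cup} extends to $\cW$ by the retraction, so we may cancel it from both arguments. Thus
$$KR_n^{i,j}(\widehat\beta)=\Hom_{\Sing}(\iota_*\cO_Y,\iota_*\cL_a\la j\ra[i]),$$
where $\iota:Y\to\cW_e$ is the inclusion.

Since $\iota$ has a retraction, (E2) gives
$$\RHom_{\cW_e}(\iota_*\cO_Y,\iota_*\cL_a)=\bigoplus_{p\ge0}R\Gamma(Y,\Sym^p(\bL_\iota^\vee)\otimes\cL_a)^\bT,$$
and likewise after twisting by any character. The complex $\bL_\iota^\vee$ is $d\mu_e:N\to\cO_Y\otimes\chi$, in degrees $1$ and $2$. Under $N=\Omega_Y\{2\}$ this map is contraction with the vector field $e$, up to sign. So for $p\ge\dim Y$ we have
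$$\Sym^p(\bL_\iota^\vee)\cong\bigl[\cdots\to\Omega^2_Y\otimes\varrho^{-2}\to\Omega_Y\otimes\varrho^{-1}\to\cO_Y\bigr]\otimes\chi^p[-2p].$$
The complex in brackets, with $\cO_Y$ in degree zero, is $\cO_{Y^e}$.

Formula \eqref{eq:sing} involves only high cohomological degrees, where the terms with $p<\dim Y$ do not contribute. Therefore
$$KR_n^{i,j}(\widehat\beta)=\bigoplus_{b\in\Z}H^{i+j-2b}(Y^e,\cL_a\otimes\chi^b\{-j\})^\bT.$$
Since $\chi=\varrho\{2\}$, this is the theorem, with the gradings \eqref{eq:degrees}. \qed

\subsection{Proof of Corollary \ref{cor:GOR}}
Normalize the complex of a positive braid so that its oriented resolution is unshifted. The stable homology is the eventual value, in each bidegree, of the normalized homology of $T(k,kd)$ as $d\to\infty$ (see \cite{GOR,Ca}). The full twist has $k(k-1)$ crossings, and the normalized crossing is $T_i\{1\}$. So by Theorem \ref{th:D}, the normalized homology is $H^*(Y^e,\cL^d)$, where
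$$\cL=\cL_{(1,\dots,1)}\{k(k-1)\}.$$

The line bundle $\cL$ is generated by the Pl\"ucker coordinates of $L_k/L_0\subset z^{-k}L_0/L_0$. The coordinate $\sigma$ dual to $z^{-1}v_1\wedge\dots\wedge z^{-k}v_1$ is an invariant section. Each of the others involves some $v_a$ with $a>1$, so it is an invariant section of some $\cL\otimes\varrho^b\{t\}$ with $b\ge1$.

Let $D\subset Y^e$ be the derived zero locus of $\sigma$. Then $\bigoplus_{d\ge0}H^*(D,\cL^d)$ is finitely generated over the polynomial ring in the other Pl\"ucker coordinates. So on $H^*(D,\cL^d)$ the least value of $b$ tends to infinity with $d$. On the other hand, in a fixed bidegree $b$ is bounded, because $i+j=c+2b$ and $|c|\le\dim Y+1$. Hence, in each bidegree, multiplication by $\sigma$ is an isomorphism for $d\gg0$. It follows that the stable homology is
$$\varinjlim_dH^*(Y^e,\cL^d)=H^*(U^e,\cO),\qquad U=\{\sigma\ne0\}\subset Y.$$

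On $U$, projection to the first coordinate is an isomorphism of $\cO$-modules $L_k/L_0\to z^{-k}\cO/\cO$. So $L_k/L_0$ determines the whole flag, and it has a unique generator
$$z^{-k}(v_1+y_2v_2+\dots+y_nv_n),\qquad y_a\in\C[z]/z^k.$$
The coefficients of the $y_a$ identify $U$ with an affine space. The vector field $e$ has components $y_{a+1}-y_2y_a$ for $2\le a\le n$, where $y_{n+1}=0$.

Put $y_2=u=\sum u_iz^i$. The coefficients of $u$ and of the components with $a<n$ form another coordinate system on $U$. Setting these components to zero gives $y_a=u^{a-1}$, and the last component becomes $-u^n$. So the Koszul complex $\cO(U^e)$ is quasi-isomorphic to the Koszul complex of the $k$ coefficients of $u^n\in\C[z]/z^k$. This is the complex in the statement.

Finally, $u_i$ has $(c,b,t)=(0,1,-2i)$ and $\xi_i$ has $(c,b,t)=(-1,n,-2i)$. By \eqref{eq:degrees}, their bidegrees are $(-2i,2i+2)$ and $(-2i-1,2i+2n)$. Up to the sign convention for the homological degree, these are the degrees predicted in \cite{GOR,GORS}. \qed

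\begin{thebibliography}{BGHW}
\bibitem[Ab]{Ab} N. Abe, A bimodule description of the Hecke category, \emph{Compos. Math.} 157 (2021).
\bibitem[AS]{AS} M. Abouzaid and I. Smith, The symplectic arc algebra is formal, \emph{Duke Math. J.} 165 (2016).
\bibitem[AN]{AN} R. Anno and V. Nandakumar, Exotic t-structures for two-block Springer fibres, arXiv:1602.00768.
\bibitem[BGHW]{BGHW} W. Ballinger, E. Gorsky, M. Hogancamp and J. Wang, Stable deformed $\mathfrak{gl}_N$ homology of torus knots, preprint (2025).
\bibitem[BN]{BN} D. Ben-Zvi and D. Nadler, Loop spaces and connections, \emph{J. Topol.} 5 (2012).
\bibitem[Be]{Be} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, \emph{Publ. Math. IH\'ES} 123 (2016).
\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution, \emph{Ann. of Math.} 178 (2013).
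\bibitem[Bo]{Bo} M. Bondarko, Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes, \emph{J. K-Theory} 6 (2010).
\bibitem[CL]{CL} J. Carrell and D. Lieberman, Vector fields and Chern numbers, \emph{Math. Ann.} 225 (1977).
\bibitem[Ca]{Ca} S. Cautis, Clasp technology to knot homology via the affine Grassmannian, \emph{Math. Ann.} 363 (2015).
\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, Quantum K-theoretic geometric Satake: the $SL_n$ case, \emph{Compos. Math.} 154 (2018).
\bibitem[CK2]{CK2} S. Cautis and J. Kamnitzer, Knot homology via derived categories of coherent sheaves II, $\mathfrak{sl}_m$ case, \emph{Invent. Math.} 174 (2008).
\bibitem[CKL]{CKL} S. Cautis, J. Kamnitzer and A. Licata, Categorical geometric skew Howe duality, \emph{Invent. Math.} 180 (2010).
\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer and S. Morrison, Webs and quantum skew Howe duality, \emph{Math. Ann.} 360 (2014).
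\bibitem[CD]{CD} H. Chen and G. Dhillon, A Langlands dual realization of coherent sheaves on the nilpotent cone, preprint (2023).
\bibitem[DR]{DR} C. Douglas and D. Reutter, Fusion 2-categories and a state-sum invariant for 4-manifolds, arXiv:1812.11933.
\bibitem[DK]{DK} I. Dumanski and V. Krylov, Noncommutative resolutions of affine Schubert varieties in type A and canonical bases, arXiv:2606.15981.
\bibitem[El]{El} B. Elias, Gaitsgory's central sheaves via the diagrammatic Hecke category, arXiv:1811.06188.
\bibitem[EW]{EW} B. Elias and G. Williamson, Soergel calculus, \emph{Represent. Theory} 20 (2016).
\bibitem[GR]{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol. II}, AMS, 2017.
\bibitem[GNR]{GNR} E. Gorsky, A. Negu\c t and J. Rasmussen, Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology, \emph{Adv. Math.} 378 (2021).
\bibitem[GOR]{GOR} E. Gorsky, A. Oblomkov and J. Rasmussen, On stable Khovanov homology of torus knots, \emph{Exp. Math.} 22 (2013).
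\bibitem[GORS]{GORS} E. Gorsky, A. Oblomkov, J. Rasmussen and V. Shende, Torus knots and the rational DAHA, \emph{Duke Math. J.} 163 (2014).
\bibitem[KRW]{KRW} M. Khovanov, L.-H. Robert and E. Wagner, A foamy approach to Soergel bimodules, arXiv:2603.22957.
\bibitem[KR]{KR} M. Khovanov and L. Rozansky, Matrix factorizations and link homology, \emph{Fund. Math.} 199 (2008).
\bibitem[MT]{MT} M. Mackaay and A.-L. Thiel, Categorifications of the extended affine Hecke algebra and the affine $q$-Schur algebra, \emph{Quantum Topol.} 8 (2017).
\bibitem[MV]{MV} I. Mirkovi\'c and M. Vybornov, Comparison of quiver varieties, loop Grassmannians and nilpotent cones in type A, with an appendix by V. Krylov, \emph{Adv. Math.} 407 (2022).
\bibitem[OR]{OR} A. Oblomkov and L. Rozansky, Knot homology and sheaves on the Hilbert scheme of points on the plane, \emph{Selecta Math.} 24 (2018).
\bibitem[QR]{QR} H. Queffelec and D. Rose, The $\mathfrak{sl}_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality, \emph{Adv. Math.} 302 (2016).
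\bibitem[RW]{RW} S. Riche and G. Williamson, Tilting modules and the $p$-canonical basis, \emph{Ast\'erisque} 397 (2018).
\bibitem[We]{We} B. Webster, Coherent sheaves and quantum Coulomb branches II: quiver gauge theories and knot homology, arXiv:2211.02099.
\end{thebibliography}

\end{document}
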